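\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Endpoint Local Smoothing for Operator-Valued Waves in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(U(t)=e^{it|D|}\) be the planar half-wave group and let \(\M\) be a semifinite tracial von Neumann algebra. For every \(4<p<\infty\) we prove
\[
 \|U(t)F\|_{L^p([1,2]\times\R^2;L^p(\M))}\le C_p\|(1-\Delta)^{\frac14-\frac1p}F\|_{L^p(\R^2;L^p(\M))},
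\]
with a constant independent of \(\M\). The Sobolev order is optimal and no logarithmic weight is needed. This settles a question left open by Lai and Liu and determines the admissible orders for all \(2\le p\le\infty\). To our knowledge the estimate is new for scalar functions as well. The main step is a power-saving incidence bound for operator-valued measures, which shows that a sparse set of focusing points uses almost no wave packet twice. The estimate transfers to quantum tori and generalized Moyal planes.
\end{abstract}
\maketitle

\section{Introduction}

An incoming circular wave of frequency \(N\) reaches its largest amplitude only during a time of length \(1/N\). Sogge's local smoothing conjecture \cite{sogge} predicts that for \(p>4\) this example governs the spacetime \(L^p\) norm of planar waves, up to an arbitrarily small loss of derivatives. We show that there is no loss, even for operator-valued waves.

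Write \(I=[1,2]\), \(U(t)=e^{it|D|}\), \(J=(1-\Delta)^{1/2}\) and \(\sigma(p)=\max\{0,\frac12-\frac2p\}\). Let \(\M\) be a von Neumann algebra with a normal faithful semifinite trace, and give \(\N_Y=L^\infty(Y)\bar\otimes\M\) the product trace. The estimate in question is
\begin{equation}\label{ls}
 \|U(t)F\|_{L^p(\N_{I\times\R^2})}\le C\|J^sF\|_{L^p(\N_{\R^2})}.
\end{equation}

For scalar functions and \(s>\sigma(p)\), Wolff \cite{wolff} proved \eqref{ls} for large \(p\), and Guth, Wang and Zhang \cite{gwz} proved it for all \(2\le p<\infty\). The work of OpenAI \cite{openai} reduced the loss to a power of a logarithm. Heo, Nazarov and Seeger \cite{hns} obtained the analogous estimate at the critical order in dimensions \(n\ge4\), for \(p>2(n-1)/(n-3)\). We know of no earlier result at the critical order in the plane for any \(4<p<\infty\).

The operator-valued problem was introduced by Hong, Lai and Wang \cite{hlw}. Lai and Liu \cite[Theorem 1.2]{ll} reached every \(s>\sigma(p)\). For \(p>4\) their bound on one frequency annulus is \(N^{\sigma(p)}(\log N)^{2/p}\), and at \(s=\sigma(p)\) they need a logarithmic weight of order at least \(\frac12+\frac1p\). They leave the unweighted estimate at that order open.

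\subsection{Main results and applications}
All constants are independent of \(\M\) and its trace.

\medskip
\paragraph{\textbf{(A) Euclidean local smoothing at the critical order.}}
For \(\psi\in C_c^\infty((1/2,2))\) put \(P_N=\psi(|D|/N)\).

\begin{theorem}\label{thm:ann}
Let \(4<p<\infty\). For all \(N\ge2\) and \(F\in L^p(\N_{\R^2})\),
\[
 \|U(t)P_NF\|_{L^p(\N_{I\times\R^2})}\le C_{p,\psi}N^{\sigma(p)}\|F\|_{L^p(\N_{\R^2})}.
\]
\end{theorem}

The annuli can be summed in \(\ell^p\). Choose \(\psi\) and \(\psi_0\in C_c^\infty(\R^2)\) with \(\psi_0(D)+\sum_{j\ge1}P_{2^j}=1\).

\begin{theorem}\label{thm:sob}
Let \(4<p<\infty\). Then
\[
 \|U(t)F\|_{L^p(\N_{I\times\R^2})}\le C_p\Big(\|\psi_0(D)F\|_p^p+\sum_{j\ge1}2^{j\sigma(p)p}\|P_{2^j}F\|_p^p\Big)^{1/p}.
\]
In particular, \eqref{ls} holds at \(s=\sigma(p)\).
\end{theorem}

The remaining sufficient conditions in the next statement are \cite[Theorem 1.2]{ll}, and the necessary conditions are \cite[Proposition 5.2]{ll}.

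\begin{corollary}
Let \(2\le p\le\infty\). The estimate \eqref{ls} holds for all \(\M\) exactly in the following cases:
\[
\begin{array}{c|cccc}
 p&p=2&2<p\le4&4<p<\infty&p=\infty\\ \hline
 s&s\ge0&s>0&s\ge\frac12-\frac2p&s>\frac12
\end{array}
\]
\end{corollary}

Theorem~\ref{thm:ann} is false at \(p=4\), where the best power of \(\log N\) lies between \(1/4\) and \(1/2\) \cite{ll,openai}. The value \(1/4\) is conjectured in the scalar case \cite[Conjecture 6.1]{hs}. We do not determine that power, and our results concern only \(p>4\).

\medskip
\paragraph{\textbf{(B) Quantum tori and generalized Moyal planes.}}
Let \(\mathcal D\) be the tensor product of a semifinite tracial algebra with a two-dimensional quantum torus or a generalized Moyal plane. The multipliers \(U_\Theta(t)\) and \(J_\Theta\) have symbols \(e^{it|\xi|}\) and \(\langle\xi\rangle\). We use the test elements of \cite[Section 5.4]{ll}.

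\begin{corollary}\label{cor:q}
For \(4<p<\infty\) and every test element \(x\),
\[
 \|U_\Theta(t)x\|_{L^p(I;L^p(\mathcal D))}\le C_p\|J_\Theta^{\sigma(p)}x\|_{L^p(\mathcal D)},
\]
uniformly in the deformation and the coefficient algebra.
\end{corollary}

\subsection{The endpoint argument}
We prove an inequality \(A\le C+\frac12A\) for the best weak-type constant. The wave is tested against a family of contractions on a lattice. As in \cite{hns}, we first remove the dense parts of this family. Their contribution is a small multiple of \(A\), because \(p>4\).

The remainder has dimension at most \(5/4\). For such a family, Proposition~\ref{prop:inc} shows that only a fraction \(L^{-c}\) of the planks of length \(L\) through one point meet a second distant point. In the operator-valued setting this fraction is measured by trace norms \(\|\mu(P)^{1/2}\mu'(P)^{1/2}\|_1\). The proof uses the high--low method of \cite{gsw,ggm}.

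It follows that the energy arriving at the remaining points is almost additive over time intervals. We measure that energy through the operator concave function \(x/(1+x)\). This lets us pass from one scale to the next with constant exactly one and a summable error.

The harmonic analysis rests on a square function estimate for the cone. Cushman, Demeter and Wu \cite{cdw} derived the scalar estimate, with the sharp logarithm, from an ordered superorthogonality property. Proposition~\ref{prop:sq} is a tracial counterpart with a cruder logarithm. Its row and column terms cancel each other, as the energies of \(\M\) and \(\M^{\mathrm{op}}\) do in \cite{ll}. No earlier local smoothing or decoupling theorem is used in the proof of Theorem~\ref{thm:ann}.

\medskip
\paragraph{\textbf{Organization.}}
Section~\ref{s2} sets up a model that is closed under rescaling. Section~\ref{s3} proves the square function estimate and two consequences. Section~\ref{s4} contains the incidence bound, and Section~\ref{s5} proves Theorem~\ref{thm:ann}. Section~\ref{s6} sums the annuli and treats quantum waves.

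\section{Preliminaries and rescaling}\label{s2}

\subsection{Tracial spaces}
We write \(|x|^2=x^*x\), and \(\rk x\) for the trace of the support projection of \(x\). Norms of \(\M\)-valued functions refer to the product trace. The weak quasi-norm is \(\|x\|_{r,\infty}=\sup_hh\,(\tr1_{(h,\infty)}(|x|))^{1/r}\); it is equivalent to a norm for \(r>1\). For a family, \(\|(G_\tau)\|_r\) and \(\|(G_\tau)\|_{r,\infty}\) denote the \(\ell^r\) sums of the individual norms. The latter dominates the weak norm of the direct sum. We use real and complex interpolation as in \cite{px}.

Integrating singular values \cite{fk} gives, for \(r>2\) and \(a=\frac{r-2}{r-1}\),
\begin{equation}\label{hol}
 |\tr(xy)|\lesssim\|x\|_1^{1-1/r}\|x\|_\infty^{1/r}\|y\|_{r,\infty},\qquad
 \|y\|_2^2\lesssim\|y\|_1^a\|y\|_{r,\infty}^{r(1-a)}.
\end{equation}
For a scalar kernel \(k\), the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
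 |k*G|^2\le\|k\|_1\,|k|*|G|^2.
\end{equation}

A \emph{configuration of mass \(m\)} is a finitely supported family of contractions \(c_z\in\M\), indexed by a translate of \(\Z^3\), with \(\sum_z\rk c_z\le m\). Put
\[
 \mu(P)=\sum_{z\in P}|c_z|^2,\qquad \langle c,G\rangle=\sum_z\tr(c_z^*G(z)).
\]
If \(G\) has spectrum in a fixed ball, then \(G=k*G\) for a fixed Schwartz function \(k\). Restriction to the lattice is then bounded, and \eqref{hol} yields
\begin{equation}\label{pair}
 |\langle c,G\rangle|\lesssim m^{1-1/r}\|G\|_{r,\infty}\qquad(r>2).
\end{equation}
We call \(c\) \emph{\(\lambda\)-sparse up to scale \(L\)} if \(\|\mu(Q)\|_\infty\le\lambda r^{5/4}\) for every cube \(Q\) of side \(1\le r\le L\).

\subsection{Planks and envelopes}
Let \(\mathfrak C\) be the class of \(\Phi\in C^\infty(\R)\) with \(\Phi(0)=\Phi'(0)=0\), \(\frac1{10}\le\Phi''\le1\) and \(|\Phi^{(k)}|\le C_k\) for \(k\ge3\). All estimates are uniform on \(\mathfrak C\). For \(z=(s,x,t)\in\R^3\) put
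\[
 \Gamma(v)=(1,v,\Phi(v)),\qquad\ell_v(z)=z\cdot\Gamma(v),\qquad y_v(z)=z\cdot\Gamma'(v).
\]
Taylor's formula gives
\begin{equation}\label{taylor}
 \ell_{v'}=\ell_v+(v'-v)y_v+O(|v'-v|^2|t|),\qquad|y_{v'}-y_v|\asymp|v'-v||t|.
\end{equation}
Let \(W_{v,\sigma,R}\) be the multiple of
\[
 \Big(1+\frac{|\ell_v|}{R\sigma^2}+\frac{|y_v|}{R\sigma}+\frac{|t|}R\Big)^{-100}
\]
with integral one, and put \(W_R=W_{0,1,R}\). The box of \(W_{v,R^{-1/2},R}\) is a \emph{plank}. A kernel is \emph{adapted} to a box if it has mass \(O(1)\) and decays rapidly off the box. If that box lies in a fixed dilate of the box of \(W\), then \(W*|k|\lesssim W\).

An \emph{\((R,\lambda)\)-family} consists of functions \(F_\theta\) on \(\R^3\), indexed by an \(R^{-1/2}\)-separated subset of a fixed bounded interval, with spectra in
\begin{equation}\label{box}
 \{\kappa\Gamma(\theta)+\eta\Gamma'(\theta)+\zeta e_3:\ \lambda^{-1}\le\kappa\le\lambda,\ |\eta|\le\lambda R^{-1/2},\ |\zeta|\le\lambda R^{-1}\}.
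\end{equation}
For \(\tau\in\sigma\Z\) write \(\theta\prec\tau\) if \(\tau\le\theta<\tau+\sigma\). For dyadic \(\sigma\in[R^{-1/2},1]\) the envelope densities of the family are
\[
 \cS_\sigma(F)=\Big(W_{\tau,\sigma,R}*\sum_{\theta\prec\tau}|F_\theta|^2\Big)_{\tau\in\sigma\Z}.
\]
We define \(\cS_\sigma(F^*)\) in the same way. Since \(F_\theta(-z)^*\) is again an \((R,\lambda)\)-family, our estimates for \(\cS_\sigma(F)\) have counterparts for \(\cS_\sigma(F^*)\).

\emph{Rescaling about \((\tau,\sigma)\)} is the change of variables
\[
 z\mapsto(\ell_\tau(z),\sigma y_\tau(z),\sigma^2t),\qquad v=\tau+\sigma v'.
\]
It replaces \(\Phi\) by \(\sigma^{-2}(\Phi(v)-\Phi(\tau)-\sigma\Phi'(\tau)v')\in\mathfrak C\). It turns \((F_\theta)_{\theta\prec\tau}\) into an \((R\sigma^2,\lambda)\)-family and \(W_{\tau,\sigma,R}\) into \(W_{R\sigma^2}\).

\begin{lemma}\label{lem:orth}
Let \((R\sigma)^{-1}\le\alpha\le\sigma\le1\). Suppose that \(G_k\) has spectrum in \(\{\lambda^{-1}\le\xi_1\le\lambda,\ |\xi_2/\xi_1-v_k|\le\lambda\alpha\}\), where the \(v_k\) are \(\alpha\)-separated and \(|v_k-\tau|\le\lambda\sigma\). Then
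\[
 W_{\tau,\sigma,R}*\Big|\sum G_k\Big|^2\lesssim\lambda^CW_{\tau,\sigma,R}*\sum|G_k|^2.
\]
\end{lemma}
\begin{proof}
Choose a function \(\eta\) with \(|\eta|\ge1\) on the box, decaying rapidly off its \(\lambda\)-dilate, whose spectrum lies in \(|\xi_1|\le(2\lambda R\sigma^2)^{-1}\), \(|\xi_2-\tau\xi_1|\le(R\sigma)^{-1}\). Multiplication by a translate of \(\eta\) changes \(\xi_2/\xi_1\) by \(O(\lambda^C\alpha)\). The products \(\eta G_k\) therefore have \(O(\lambda^C)\)-overlapping spectra. Apply Plancherel's identity to \(\eta G_k\upsilon\) for each vector \(\upsilon\), and average over the translates with the weight \(W_{\tau,\sigma,R}\).
\end{proof}

\subsection{The model propagator}
Fix \(\beta\in C_c^\infty((0,\infty))\) equal to one on \([1/4,4]\) and \(\beta_0\in C_c^\infty((-2,2))\) equal to one on \([-1,1]\). With \(v=\xi_2/\xi_1\), define
\[
 \mathcal Tf(z)=(2\pi)^{-2}\int_{\R^2}e^{i\xi_1\ell_v(z)}\beta(\xi_1)\beta_0(v)\widehat f(\xi)\,d\xi.
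\]
Take a real \(\chi\in C_c^\infty((-1,1))\) with \(\sum_k\chi(\cdot-k)^2=1\), and \(0\le\tilde\beta\le1\) in \(C_c^\infty((0,\infty))\) equal to one on the support of \(\beta\). For \(L\ge1\) and \(\theta\in L^{-1/2}\Z\cap[-3,3]\), let \(\chi_\theta\) be the spatial multiplier with symbol \(\chi(L^{1/2}(v-\theta))\tilde\beta(\xi_1)\).

If the symbol of \(\mathcal T\) is replaced by a bump function on this cap, rescaling and integration by parts bound the kernel by
\begin{equation}\label{ker}
 C_DL^{-1/2}(1+|t|/L)^D(1+|\ell_\theta|+L^{-1/2}|y_\theta|)^{-D}
\end{equation}
for every \(D\). Taking \(L=1+|t|\) gives
\begin{equation}\label{infty}
 \|\mathcal Tf(\cdot,t)\|_\infty\lesssim(1+|t|)^{1/2}\|f\|_\infty.
\end{equation}
Interpolation between \(p=2\) and \(p=\infty\) gives \(\|(\chi_\theta f)\|_p\lesssim\|f\|_p\).

Fix \(4<p<\infty\). Let \(A(N)\) be the least constant such that
\[
 \|\mathcal Tf\|_{L^{p,\infty}(|t|\le N)}\le A(N)N^{1/2-1/p}\|f\|_p
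\]
for all \(\Phi\), \(\M\) and \(f\). Interpolating \eqref{infty} with the \(L^2\) bound gives \(A(N)\lesssim N^{1/p}\). Hence
\[
 B(N)=1+\sup_{N'\ge1}\min\{1,N/N'\}A(N')
\]
is finite. We shall prove that \(B(N)\) is bounded.

Fix an even Schwartz function \(\phi\ge0\) with compact spectrum and \(\phi\ge1\) on \([-4,4]\). Our standing notation in Section~\ref{s5} is
\begin{equation}\label{stand}
\begin{gathered}
 B=B(N),\qquad N^{1/2-1/p}\|f\|_p\le1,\qquad u=\mathcal Tf,\\
 F=\phi(t/N)u,\qquad F_\theta^L=\chi_\theta F.
\end{gathered}
\end{equation}
For \(L\le N\), the \(F^L_\theta\) form an \((L,C)\)-family. Rescale about \((\theta,\sigma)\) with \(\sigma=L^{-1/2}\). Then \(\chi_\theta u\) becomes a wave of the same type with data \(\beta_0(v)\chi_\theta f\). Its weak norm on \(|t|\le2^kN\) is at most
\[
 \sigma^{-2/p}A(2^kN\sigma^2)(2^kN\sigma^2)^{1/2-1/p}\|\beta_0(v)\chi_\theta f\|_p.
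\]
Summing in \(k\) against the decay of \(\phi\), and then in \(\theta\), we obtain
\begin{equation}\label{caps}
 \|(F^L_\theta)\|_{p,\infty}\lesssim BL^{2/p-1/2}\qquad(1\le L\le N).
\end{equation}

\section{Square functions and large packets}\label{s3}

In this section \((F_\theta)\) is an \((R,\lambda)\)-family, and \(X\lessapprox Y\) means \(X\le C_\varepsilon\lambda^CR^\varepsilon Y\) for every \(\varepsilon>0\).

\subsection{Row and column cancellation}

\begin{proposition}\label{prop:sq}
We have
\[
 \Big\|\sum F_\theta\Big\|_4^4\lesssim\lambda^C\log^8(2+R)\Big(\Big\|\sum|F_\theta|^2\Big\|_2^2+\Big\|\sum|F_\theta^*|^2\Big\|_2^2\Big).
\]
\end{proposition}
\begin{proof}
We first determine which quadruples interact. A point of \eqref{box} has the form \(\kappa\Gamma(v)+\zeta'e_3\) with \(|v-\theta|\le\lambda^2R^{-1/2}\) and \(|\zeta'|\le2\lambda^3/R\). After splitting into \(O(\lambda^3)\) families, we may assume that the indices are \(C\lambda^3R^{-1/2}\)-separated. Label them \(1,\dots,2^d\) in increasing order, adding zero functions if necessary, with \(1\le d\lesssim\log(2+R)\).

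Given an interval of indices, choose \(v_-<v_+\) in the middle of the gaps that bound it. Let \(\alpha_1+\alpha_2v\) be the chord of \(\Phi\) over \([v_-,v_+]\). By strict convexity, \(\xi_3-\alpha_1\xi_1-\alpha_2\xi_2\) is negative on the spectra inside the interval and positive on those outside. Therefore
\begin{equation}\label{van}
 [ijkl]:=\int\tr(F_i^*F_jF_k^*F_l)=0
\end{equation}
whenever some interval contains one of the sets \(\{i,k\}\), \(\{j,l\}\) and misses the other.

Let \(K\) be a dyadic interval of indices and put \(\epsilon_{ij}=\operatorname{sgn}(j-i)\). With all sums taken over \(K\), define
\[
 F_K=\sum F_i,\quad J_K=\sum\epsilon_{ij}F_i^*F_j,\quad J_K'=\sum\epsilon_{ij}F_iF_j^*,\quad Z_i=\sum_j\epsilon_{ij}F_j.
\]
Both \(J_K\) and \(J_K'\) are skew-adjoint, so cyclicity of the trace gives
\[
 \|J_K\|_2^2+\|J_K'\|_2^2=-\sum(\epsilon_{ij}\epsilon_{kl}+\epsilon_{jk}\epsilon_{li})[ijkl].
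\]
Suppose that \(\{i,k\}\) and \(\{j,l\}\) are disjoint. If they do not interlace, \eqref{van} applies. If they do, exactly one of the four signs differs from the other three, and the coefficient vanishes.

The terms with \(i=j\) sum to \(\sum\|Z_iF_i^*\|_2^2\), as do those with \(k=l\). The terms with \(j=k\) sum to \(\sum\|F_i^*Z_i\|_2^2\), as do those with \(l=i\). The only nonzero terms counted twice are \([iikk]\) and \([ijji]\), with coefficient one, and these are nonnegative. Hence
\begin{equation}\label{levy}
 \|J_K\|_2^2\le2\sum_{i\in K}\big(\|Z_iF_i^*\|_2^2+\|F_i^*Z_i\|_2^2\big).
\end{equation}

Let \(S^4\) be the expression in parentheses in the proposition. Let \(D^4\) be the largest value of \(\sum_K\|F_K\|_4^4\) over one generation of dyadic intervals. Put \(S_K=\sum_{i\in K}|F_i|^2\). Positivity gives \(\sum_K\|S_K\|_2^2\le S^4\) in each generation.

Each \(Z_i\) is a signed sum of at most \(d\) terms \(F_{K'}\), where \(i\) belongs to the sibling \(K''\) of \(K'\). Thus
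\[
 \sum_{i\in K}\|Z_iF_i^*\|_2^2\le d\sum_{K'\subsetneq K}\|F_{K'}\|_4^2\|S_{K''}\|_2.
\]
The other sum in \eqref{levy} is bounded in the same way. It follows that \(\sum_K\|J_K\|_2^2\lesssim d^2D^2S^2\) in each generation.

Let \(K_\pm\) be the children of \(K\), and put \(E_K=F_{K_-}^*F_{K_+}\). By \eqref{van}, \(E_K\) is orthogonal to \(E_K^*\), and the \(E_K\) of one generation are mutually orthogonal. Moreover,
\[
 E_K-E_K^*=J_K-J_{K_-}-J_{K_+},\qquad|F_K|^2=S_K+\sum_{K'\subset K}(E_{K'}+E_{K'}^*).
\]
The first identity gives \(\sum_K\|E_K\|_2^2\lesssim d^2D^2S^2\) in each generation. The second then gives \(D^2\le S^2+Cd^2DS\). Therefore \(D\lesssim d^2S\).
\end{proof}

\subsection{Envelopes and large packets}
The case \(r=2\) of the next lemma is the Kakeya-type estimate of \cite{gwz}.

\begin{lemma}\label{lem:kak}
There is a decomposition \(\sum|F_\theta|^2=\sum_\sigma G_\sigma\) over dyadic \(\sigma\in[R^{-1/2},1]\) such that
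\[
 \|G_\sigma\|_2\lesssim\lambda^C\|\cS_\sigma(F)\|_2,\qquad
 \|G_\sigma\|_{r,\infty}\lesssim\lambda^C\sigma^{2/r-1}\|\cS_\sigma(F)\|_{r,\infty}\quad(r>2).
\]
If \(\sigma<1\), the spectrum of \(G_\sigma\) lies in \(|\xi|\gtrsim(R\sigma)^{-1}\).
\end{lemma}
\begin{proof}
Use the coordinates \((\kappa,\eta,\zeta)\) of \eqref{box}. Let \(Q_{\theta,\sigma}\) be a smooth even product cutoff, equal to one on
\[
 R\sigma^2|\kappa|\le8\lambda,\qquad R\sigma|\eta|\le8\lambda,\qquad R|\zeta|\le8\lambda
\]
and supported in the double of this box. Put \(Q_{\theta,2}=0\) and
\[
 G_{\sigma,\tau}=\sum_{\theta\prec\tau}(Q_{\theta,\sigma}-Q_{\theta,2\sigma})|F_\theta|^2,\qquad G_\sigma=\sum_\tau G_{\sigma,\tau}.
\]
The smallest \(\sigma\) reproduces \(|F_\theta|^2\), so the sum telescopes. The kernels are real and bounded by \(C\lambda^CW_{\tau,\sigma,R}\). Hence \(\pm G_{\sigma,\tau}\lesssim\lambda^C\cS_\sigma(F)_\tau\). This settles \(\sigma=1\).

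For \(\sigma<1\), write \(\eta_v=\xi_2-v\xi_1\) and \(\zeta_v=\xi_3-\xi_1\Phi(v)-\eta_v\Phi'(v)\). On the spectrum of \(G_{\sigma,\tau}\),
\[
 R\sigma^2|\xi_1|+R\sigma|\eta_\tau|\asymp\lambda,\qquad R|\zeta_\tau|\lesssim\lambda.
\]
This gives the last assertion. These regions have bounded overlap in \(\tau\). Indeed, if \(R\sigma^2|\xi_1|\gtrsim\lambda\), the bound on \(\eta_\tau\) confines \(\tau\) to an interval of length \(O(\sigma)\). Otherwise \(R\sigma|\eta_\tau|\gtrsim\lambda\). Since \(\eta_v\) is affine in \(v\) and \(\partial_v\zeta_v=-\eta_v\Phi''(v)\), the bound on \(\zeta_\tau\) then confines \(\tau\) to two such intervals.

Let \(\widetilde Q_\tau\) be smooth cutoffs equal to one on these regions. The map \((g_\tau)\mapsto\sum\widetilde Q_\tau g_\tau\) has norm \(O(1)\) on \(L^2\) and \(O(1/\sigma)\) on \(L^\infty\). Real interpolation completes the proof.
\end{proof}

For \(h>0\) split
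\[
 F_\theta^\sharp=F_\theta1_{(h,\infty)}(|F_\theta|),\qquad F_\theta^\flat=F_\theta-F^\sharp_\theta.
\]
Let \(k_\theta\) be kernels whose Fourier transforms are bump functions on slightly larger boxes \eqref{box}. Up to factors \(\lambda^C\), they are adapted to the planks.

\begin{lemma}\label{lem:big}
Let \(p>4\) and \(a=\frac{p-4}{p-2}\). Suppose that \(\|(F_\theta)\|_{p,\infty}\le X\), and that \(\cS_\sigma(F)\) and \(\cS_\sigma(F^*)\) have \(L^{p/2,\infty}\) norm at most \(Y^2\) for all \(\sigma\). Then
\[
 \Big\|\sum k_\theta*F_\theta^\sharp\Big\|_4^4\lessapprox h^{4-p}X^{pa}Y^{p(1-a)}.
\]
\end{lemma}
\begin{proof}
We have \(|F_\theta^\sharp|^2\le|F_\theta|^2\), and likewise for the adjoints. By \eqref{cs}, the envelope densities of \((k_\theta*F_\theta^\sharp)\) have weak norm \(\lessapprox Y^2\). Their \(L^1\) norms are \(\lessapprox\sum\|F^\sharp_\theta\|_2^2\lesssim h^{2-p}X^p\). By \eqref{hol}, their squared \(L^2\) norms are \(\lessapprox(h^{2-p}X^p)^aY^{p(1-a)}\). Apply Proposition~\ref{prop:sq} and Lemma~\ref{lem:kak}.
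\end{proof}

We also need a weak operator-valued form of cone decoupling. The sharp scalar inequality is due to Bourgain and Demeter \cite{bd}.

\begin{proposition}\label{prop:dec}
For each \(\gamma>0\) there is \(4<p_1<\infty\) such that
\[
 \Big\|\sum F_\theta\Big\|_{p_1}^{p_1}\lesssim_\gamma\lambda^CR^{\frac{p_1-4}2+\gamma}\sum\|F_\theta\|_{p_1}^{p_1}.
\]
\end{proposition}
\begin{proof}
Let \(p>4\) and normalize \(\|(F_\theta)\|_p=1\). We show that if
\begin{equation}\label{weakdec}
 \Big\|\sum F_\theta\Big\|_{p,\infty}^p\lessapprox R^{\frac{p-4}2+\gamma}
\end{equation}
holds for all families, then it holds with \(\frac\gamma2+\frac2{p-2}\) in place of \(\gamma\).

For \(\tau\in R^{-1/4}\Z\) put \(F_\tau=\sum_{\theta\prec\tau}F_\theta\). These functions form an \((R^{1/2},C\lambda)\)-family, to which we apply Lemma~\ref{lem:big}. By rescaling and \eqref{weakdec}, we may take \(X^p\lessapprox R^{(p-4)/4+\gamma/2}\).

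To bound its densities at aperture \(\sigma\), split each \(F_\tau\) into blocks of aperture \(\alpha=(R^{1/2}\sigma)^{-1}\). Each block has \(O(1/\sigma)\) terms. Lemma~\ref{lem:orth} bounds a density by \(C\lambda^C\sigma^{-1}\) times an average of a sum of \(O(\sigma R^{1/2})\) squares \(|F_\theta|^2\). Thus we may take \(Y^2\lessapprox R^{1/2}\).

Given \(\Lambda>0\), choose reproducing kernels \(k_\tau\) and \(h=c\lambda^{-C}\Lambda R^{-1/4}\), so that \(\|\sum k_\tau*F_\tau^\flat\|_\infty\le\Lambda/2\). Chebyshev's inequality gives
\[
 \Lambda^p\tr1_{(\Lambda,\infty)}\Big(\Big|\sum F_\theta\Big|\Big)
 \lessapprox R^{\frac{p-4}4}X^{pa}Y^{p(1-a)}\lessapprox R^{\frac{p-4}2+\frac{a\gamma}2+1-a}.
\]
Since \(1-a=2/(p-2)\), this is the asserted improvement.

H\"older's inequality gives \eqref{weakdec} with \(\gamma=3/2\). Finitely many iterations give it for any \(\gamma>4/(p-2)\). Choose \(p\) large. The map \((G_\theta)\mapsto\sum k_\theta*G_\theta\) has norm \(O(\lambda^CR^{1/2})\) on \(L^\infty\), so real interpolation gives the strong estimate at \(p_1=p+1\).
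\end{proof}

\section{Incidences between sparse configurations}\label{s4}

Let \(c,c'\) be configurations of mass \(m\), with measures \(\mu,\mu'\). Throughout this section they are supported in \(|t|\le L\), and the times in their supports differ by at least \(L/\lambda\), where \(\lambda\ge1\). Define
\begin{gather*}
 P=P(v,\ell,y;a,b)=\{|\ell_v-\ell|\le a,\ |y_v-y|\le b,\ |t|\le L\},\\
 \cF_q(a,b)=\int_{-4}^4\iint\|\mu(P)^{1/2}\mu'(P)^{1/2}\|_q^q\,\frac{d\ell\,dy}{ab}\,dv,\qquad
 \cG_q(a)=\cF_q(a,\sqrt{aL}).
\end{gather*}
The Cauchy--Schwarz inequality gives \(\cF_1\lesssim m\). We improve this bound by a power.

\begin{proposition}\label{prop:inc}
There are absolute constants \(C\) and \(0<c_0<1\) such that, if \(c\) is \(\lambda\)-sparse up to scale \(L\), then
\[
 \cF_1(\lambda,\lambda L^{1/2})\lesssim\lambda^CL^{-c_0}m.
\]
\end{proposition}

\subsection{Changing the widths}
Let \(X_P\) be the block matrix \((c_zc_{z'}'^{\,*})_{z,z'\in P}\). Polar decomposition shows that \(\|X_P\|_q=\|\mu(P)^{1/2}\mu'(P)^{1/2}\|_q\). In particular, this norm increases with \(P\).

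\begin{lemma}\label{lem:width}
If \(a'\ge2a\) and \(b'\ge2b\), then \(\cF_1(a,b)\lesssim\cF_1(a',b')\). If \(1\le q\le2\), \(a\le L\) and \(b\le\sqrt{aL}\), then
\begin{equation}\label{trans}
 \cF_q(a,b)\lesssim\big(\lambda b/\sqrt{aL}\big)^{q-1}\cG_q(Ca).
\end{equation}
\end{lemma}
\begin{proof}
Let \((P_\alpha)\) be a family of sets with a measure \(d\alpha\). Suppose that each point lies in \(P_\alpha\) for a set of \(\alpha\) of measure at most \(A_1\). Suppose that each pair of points from the two supports does so for a set of measure at most \(A_2\). Every block matrix \(X\) indexed by the two supports then satisfies
\begin{equation}\label{block}
 \int\|X_{P_\alpha}\|_q^q\,d\alpha\le A_1^{2-q}A_2^{q-1}\|X\|_q^q.
\end{equation}
For \(q=2\), expand the square. For \(q=1\), factor \(X\) into two \(L^2\) matrices and use the Cauchy--Schwarz inequality. Interpolation gives the remaining exponents.

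For the first assertion, fix \(v\) and tile the \((\ell,y)\)-plane by rectangles of size \(\frac{a'}2\times\frac{b'}2\). Each small box centered in a tile lies in each large box centered there. Apply \eqref{block} with \(q=1\) and \(A_1=4\), and average over the large boxes.

For \eqref{trans}, parametrize a box by \(v\) and its center in the plane \(t=0\). Partition the directions into intervals of length comparable to \(\sqrt{a/L}\). For each interval, partition the centers into \(a\times\sqrt{aL}\) rectangles in the coordinates of one of its directions. By \eqref{taylor}, each box of widths \((a,b)\) in a resulting cell lies in each box of widths \((Ca,\sqrt{CaL})\) in that cell.

On a cell we have \(A_1\lesssim\sqrt{a/L}\). The time separation and the second relation in \eqref{taylor} give \(A_2\lesssim\lambda b/L\). For the large boxes the cell has normalized measure comparable to \(\sqrt{a/L}\). Apply \eqref{block}, average over the large boxes and sum over the cells.
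\end{proof}

\subsection{One high--low step}
Take \(p_1\) from Proposition~\ref{prop:dec} with \(\gamma=1/80\), and put \(q=2p_1/(2p_1-1)\). Let \(\delta>0\) be small, let \(M\asymp L^\delta\) be a power of two, and put \(K=M^\delta\). Let \(n(a)\) be the supremum of \(\|\mu(Q)\|_\infty\) over cubes of side \(a\). Exponents written as \(M^C\) do not depend on \(\delta\).

\begin{lemma}\label{lem:hl}
For \(1\le a\le L\),
\[
 \cG_q(a)\lesssim_\delta K^2M^{1-q}\cF_q(2KMa,K\sqrt{aL})+M^C(L^\gamma n(a))^{q-1}m.
\]
\end{lemma}
\begin{proof}
Put \(b=\sqrt{aL}\) and \(R=L/a\). Split \(\phi=\phi^{\rm lo}+\phi^{\rm hi}\) by a smooth even cutoff at frequency \(1/M\). Then \(|\phi^{\rm lo}(r)|\lesssim_DM^{-1}(1+|r|/M)^{-D}\). Define
\[
 E(v,\ell,y)=\sum_z\phi^{\rm hi}\Big(\frac{\ell_v(z)-\ell}a\Big)\phi\Big(\frac{y_v(z)-y}b\Big)\phi\Big(\frac{t_z}L\Big)|c_z|^2.
\]
Let \(P^+\) be the box concentric with \(P\) of widths \((KMa,Kb)\). Since \(\phi\ge1\) on \([-1,1]\),
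\begin{equation}\label{split}
 \mu(P)\le|E|+E'+CM^{-1}\mu(P^+),
\end{equation}
where \(E'\ge0\) collects the tails outside \(P^+\). In the measure defining \(\cG_q(a)\) we have \(\|E'\|_1\lesssim m\). For large \(D\) we also have \(\|E'\|_\infty\lesssim K^{-D}L^Cn(a)\lesssim n(a)\). We claim that
\begin{equation}\label{high}
 \big\||E|+E'\big\|_{p_1'}\lesssim M^Cm^{1/p_1'}(L^\gamma n(a))^{1/p_1}.
\end{equation}

Only \(E\) remains to be estimated. Pair it with \(G(v,\ell,y)\), where \(\|G\|_{p_1}=1\). The result is \(\sum_z\tr(|c_z|^2\Psi(z/a))\), where \(\Psi=\int\Psi_v\,dv\) and
\[
 \Psi_v(z/a)=\phi\Big(\frac{t_z}L\Big)\iint G\,\phi^{\rm hi}\Big(\frac{\ell_v(z)-\ell}a\Big)\phi\Big(\frac{y_v(z)-y}b\Big)\frac{d\ell\,dy}{ab}.
\]
Young's inequality gives \(\int\|\Psi_v\|_{p_1}^{p_1}dv\lesssim R^{3/2}\). For each \(v_0\), the functions \(\Psi_v\) with \(v\in v_0+R^{-1/2}\Z\) split into an \((R,CM)\)-family and the reflection of one. Apply Proposition~\ref{prop:dec} and average over \(v_0\) to obtain
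\[
 \|\Psi\|_{p_1}^{p_1}\lesssim M^CR^{-p_1/2}R^{\frac{p_1-4}2+\gamma}R^{1/2}R^{3/2}=M^CR^\gamma.
\]
The spectrum of \(\Psi\) lies in a fixed ball. The pairing therefore equals \(\int\tr(w\Psi)\), where \(w=\sum_zk(z/a-\cdot)|c_z|^2\) for a fixed Schwartz function \(k\). Since \(\|w\|_1\lesssim m\) and \(\|w\|_\infty\lesssim n(a)\), we obtain \eqref{high}.

On positive operators, \(x\mapsto\tr x^{q/2}\) is increasing, concave and subadditive \cite{fk}. We can therefore insert \eqref{split} into \(\tr(\mu'(P)^{1/2}\mu(P)\mu'(P)^{1/2})^{q/2}\) and treat the terms separately. Since \(2/q=1/p_1'+1\), H\"older's inequality and \eqref{high} bound the contribution of \(|E|+E'\) by \(M^C(L^\gamma n(a))^{q-1}m\).

For the last term, insert an average over \(\ell_0\) with \(|\ell-\ell_0|\le Ma\). Then \(P^+\subset P^{++}=P(v,\ell_0,y;2KMa,Kb)\). For fixed \(\ell_0\), the average of \(\mu'(P)\) over \(\ell\) is at most \(CM^{-1}\mu'(P^{++})\). By concavity, this term contributes at most
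\[
 CM^{-q}\iiint\|X_{P^{++}}\|_q^q\,\frac{d\ell_0\,dy}{ab}\,dv=2CK^2M^{1-q}\cF_q(2KMa,Kb).\qedhere
\]
\end{proof}

\subsection{Choice of scale: proof of Proposition~\ref{prop:inc}}
By the trivial bound, we may assume that \(L\) is large and \(\lambda\le L^{1/100}\). We first make the density of \(c\) uniform at the scales \(r_j=M^j\le L\).

Proceed upward in \(j\). On each dyadic cube \(Q\) of side \(r_j\), multiply the current configuration on the right by the spectral projections of \(\mu(Q)\) for the intervals \([0,1],(1,2],(2,4],\dots\). These projections commute with \(\mu(Q)\), so the sums over larger cubes decrease. They are constant on smaller cubes, so the norms and ranks of those sums do not increase.

This writes \(c\) as a sum of \((C\log L)^{C/\delta}\) configurations of mass \(m\). For each of them there are numbers \(1\le n_j\lesssim\lambda r_j^{5/4}\) such that the dyadic cubes of side \(r_j\) satisfy
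\begin{equation}\label{reg}
 \|\mu(Q)\|_\infty\le n_j,\qquad\sum_Q\rk\mu(Q)\le2m/n_j.
\end{equation}
For \(n_j=1\) the rank bound is the definition of mass. Since \(X_P\) is linear in \(c\), it suffices to treat one such configuration.

Among the scales \(r_j\ge L^{1/20}\), let \(\rho\) maximize \(n_jr_j^{-3/2}\), and let \(n\) be the corresponding \(n_j\). Comparison with the first of these scales gives \(\lambda\rho^{-1/4}\gtrsim(ML^{1/20})^{-3/2}\). Hence, for small \(\delta\),
\begin{equation}\label{best}
 L^{1/20}\le\rho\le L^{1/2},\qquad n(a)\lesssim M^3n\,(a/\rho)^{3/2}\quad(\rho\le a\lesssim L).
\end{equation}

For \(a\le L/M^2\), Lemma~\ref{lem:hl} and \eqref{trans} give, with \(a^+=CKMa\),
\[
 \cG_q(a)\lesssim\lambda K^5(a/a^+)^{\frac32(q-1)}\cG_q(a^+)+M^C(L^\gamma n(a))^{q-1}m.
\]
For \(L/M^2<a\lesssim L\), each box is covered by \(M^C\) cubes of side \(a\). H\"older's inequality then gives \(\cG_q(a)\lesssim M^Cn(a)^{q-1}m\). Starting at \(a=C\rho\), we reach this range in at most \(2/\delta\) steps. The factor \((a/a^+)^{3(q-1)/2}\) offsets the growth of \(n(a)\) in \eqref{best}, so
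\[
 \cG_q(C\rho)\lesssim_\delta\lambda^{2/\delta}M^C(L^\gamma n)^{q-1}m.
\]

Finally, consider boxes of widths \((\rho,2\lambda L^{1/2})\). Since \(\rho\le L^{1/2}\), a cube of side \(\rho\) meets such boxes in a set of normalized measure \(O(1)\). By \eqref{reg}, the integral of \(\rk\mu(P)\) is \(O(m/n)\). Lemma~\ref{lem:width} and H\"older's inequality now give
\begin{align*}
 \cF_1(\lambda,\lambda L^{1/2})&\lesssim\cF_1(\rho,2\lambda L^{1/2})
 \lesssim(m/n)^{1-1/q}\cF_q(\rho,2\lambda L^{1/2})^{1/q}\\
 &\lesssim_\delta\lambda^{C/\delta}M^C(L^\gamma\rho^{-1/2})^{1-1/q}m.
\end{align*}
Here \(L^\gamma\rho^{-1/2}\le L^{-1/80}\). Choosing \(\delta\) sufficiently small proves the proposition. \qed

\section{The energy recursion: proof of Theorem~\ref{thm:ann}}\label{s5}

We use the notation \eqref{stand}. Configurations are supported in \(|t|\le N\) and have mass \(m\). Put \(h_0=Bm^{-1/p}\). By \eqref{pair} and \eqref{caps}, \(|\langle c,F\rangle|\lesssim h_0m\). Our aim is to gain a small factor in this bound.

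\subsection{Envelope bounds}

\begin{lemma}\label{lem:env}
For \(1\le L\le N\) and dyadic \(\sigma\in[L^{-1/2},1]\),
\[
 \|\cS_\sigma(F^L)\|_{p/2,\infty}\lesssim B^2L^{4/p-1}.
\]
The same holds for the adjoints.
\end{lemma}
\begin{proof}
Put \(e(L,\sigma)=L^{1-4/p}\|\cS_\sigma(F^L)\|_{p/2,\infty}\) and \(\rho=L\sigma^2\). Each density has \(O(\rho^{1/2})\) terms, so \eqref{caps} gives
\begin{equation}\label{crude}
 e(L,\sigma)\lesssim\rho^{1/2}B^2.
\end{equation}
In particular, \(e_*=\sup e\) is finite.

We next show that \(e(N,\sigma)\lesssim1\). The density at \(\tau\) is the squared modulus of the column \((W_{\tau,\sigma,N}(Y)^{1/2}F^N_\theta(\cdot-Y))_{\theta\prec\tau,\,Y}\), which is linear in \(f\). Plancherel's identity gives \(\|\cS_\sigma(F^N)\|_1\lesssim N\|f\|_2^2\). We claim that \(\|\cS_\sigma(F^N)\|_\infty\lesssim\|f\|_\infty^2\).

To see this, cut \(f\) smoothly to an enlarged cap and rescale, which reduces us to \(\sigma=1\) with a new value of \(N\). Fix \(t\) and a disk \(\Delta\) of radius \(N\), and split \(f\) at distance \(C(N+|t|)\) from \(\Delta\). Plancherel's identity for the near part and \eqref{ker} for the far part give
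\[
 \int_\Delta\sum_\theta|\chi_\theta u(\cdot,t)|^2\lesssim N^2(1+|t|/N)^C\|f\|_\infty^2.
\]
The factor \(\phi(t/N)\) absorbs the growth in \(t\), which proves the claim. Interpolation yields \(\|\cS_\sigma(F^N)\|_{p/2}\lesssim N^{2/p}\|f\|_p^2\le N^{4/p-1}\).

For general \(L\), put \(R=\min\{L\rho,N\}\), so that \(R^{1/2}\le L\sigma\). Write \(F^L_\theta=\sum_{\theta'}\chi_\theta\chi_{\theta'}F^R_{\theta'}\). Lemma~\ref{lem:orth} and \eqref{cs} bound \(\cS_\sigma(F^L)_\tau\) by a constant times the sum of
\[
 W_{\tau',\sigma,L}*\sum_{\theta'\prec\tau'}|F^R_{\theta'}|^2
\]
over \(O(1)\) neighbors \(\tau'\) of \(\tau\). Rescale about \((\tau',\sigma)\). The weight becomes \(W_\rho\), and the functions become an \((R\sigma^2,C)\)-family.

We have \(W_\rho\lesssim W_\rho*k\) for a probability kernel \(k\) with spectrum in \(|\xi|\lesssim1/\rho\). Convolution with \(k\) annihilates the term \(G_{\sigma'}\) of Lemma~\ref{lem:kak} unless \(\sigma'\gtrsim L/R\). Undoing the rescaling and summing in \(\tau\) gives
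\[
 e(L,\sigma)\lesssim\sum_{\sigma'\gtrsim L/R}(\sigma'R/L)^{4/p-1}e(R,\sigma\sigma').
\]
If \(R=N\), the right side is \(O(1)\). If \(R=L\rho\), then \(\rho'=R(\sigma\sigma')^2\) equals \((\sigma'R/L)^2\). Use \eqref{crude} for \(\rho'\le\rho_0\) and \(e_*\) for the other terms. We obtain
\[
 e_*\lesssim\rho_0^{1/2}B^2+\rho_0^{2/p-1/2}e_*.
\]
A large constant \(\rho_0\) gives \(e_*\lesssim B^2\). For the adjoints, apply the result to \(f(-\cdot)^*\).
\end{proof}

\subsection{Small energy gives a small pairing}
Fix \(L\le N\) and write \(F_\theta=F_\theta^L\). Multiply the symbol of \(\chi_\theta\) by a cutoff in \(\zeta\) at scale \(1/L\). This gives kernels \(k_\theta\), adapted to the planks, with \(F=\sum k_\theta*F_\theta\).

\begin{lemma}\label{lem:loc}
For each \(c_1>0\) there is \(c_2>0\) with the following property. Suppose that projections \(\pi_\theta(X)\), \(X\in\R^3\), satisfy
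\begin{align}
 \sum_\theta\|F_\theta\pi_\theta\|_2^2&\lesssim L^{1-c_1}h_0^2m,\label{ha}\\
 \sum_{\theta,z}\int|k_\theta(z-X)|\,\|c_z(1-\pi_\theta(X))\|_1\,dX&\lesssim L^{1/2-c_1}m.\label{hb}
\end{align}
Then \(|\langle c,F\rangle|\lesssim L^{-c_2}h_0m\).
\end{lemma}
\begin{proof}
Take \(p_1\) from Proposition~\ref{prop:dec} with \(\gamma=c_1/2\), and put \(\epsilon=c_1/(4p_1)\). Split the \(F_\theta\) at height \(h=h_0L^{\epsilon-1/2}\), and write
\begin{align*}
 F&=\sum k_\theta*F_\theta^\sharp+\sum k_\theta*(F_\theta^\flat\pi_\theta)+\sum k_\theta*(F_\theta^\flat(1-\pi_\theta))\\
 &=G_1+G_2+G_3.
\end{align*}
By \eqref{caps} and Lemma~\ref{lem:env}, Lemma~\ref{lem:big} applies with \(X,Y\lesssim BL^{2/p-1/2}\). It gives
\[
 \|G_1\|_4^4\lesssim L^{-\epsilon(p-4)/2}h_0^4m.
\]
The operator \(F_\theta^\flat\) is also a projection times \(F_\theta\), so \(\|F^\flat_\theta\pi_\theta\|_2\le\|F_\theta\pi_\theta\|_2\). Proposition~\ref{prop:dec} and \eqref{ha} give
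\[
 \|G_2\|_{p_1}^{p_1}\lesssim L^{\frac{p_1-4}2+\gamma}h^{p_1-2}L^{1-c_1}h_0^2m\le L^{-c_1/4}h_0^{p_1}m.
\]
Apply \eqref{pair} to \(G_1\) and \(G_2\). Finally, \eqref{hb} gives \(|\langle c,G_3\rangle|\lesssim L^{\epsilon-c_1}h_0m\).
\end{proof}

\subsection{Passing between scales}
Fix a small \(\delta>0\), to be chosen in terms of the constants in Proposition~\ref{prop:inc}. Let \(\omega_z^L(\theta,X)\) be the indicator of
\[
 |\ell_\theta(X-z)|\le L^\delta,\qquad|y_\theta(X-z)|\le L^{1/2+\delta},\qquad|t_X-t_z|\le L^{1+\delta}.
\]
For a set of times \(S\), put
\[
 H_S^L(\theta,X)=\sum_{t_z\in S}\omega_z^L(\theta,X)|c_z|^2,\qquad m(S)=\sum_{t_z\in S}\rk c_z.
\]
In this subsection \(I\) denotes an arbitrary time interval. With the caps \(\chi_\theta\) of scale \(L\), define
\[
 \cQ_I^L(H)=\frac1{|I|}\sum_\theta\int_{\R^2\times I}\tr\big(H(\theta,X)|\chi_\theta u(X)|^2\big)\,dX.
\]
Norms of functions of \((\theta,X)\) use counting measure times \(dX\). Let \(g(x)=x/(1+x)\).

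\begin{lemma}\label{lem:tr}
Let \(I'\subset I\) and \(S\subset I\), where \(|I|=L\) is large. Let \(1\le L'\le2L^{1-\delta}\) and \(\Lambda\ge1\). Then
\[
 \cQ_{I'}^{L'}\big(g(\Lambda H_S^{L'})\big)\le\cQ_I^L\big(g(2\Lambda H_S^L)+T\big),
\]
where \(0\le T\le1\) and \(\|T\|_1\lesssim\Lambda L^{-10}m(S)\).
\end{lemma}
\begin{proof}
Let \(V\) send a function on \(\R^2\) to the cap pieces of its evolution by \(e^{it\xi_1\Phi(v)}\), restricted to \(\R^2\times I\) with measure \(dX/|I|\). Define \(V'\) in the same way from \(I'\) and \(L'\). Both are contractions on \(L^2\), and \(V^*Vu(\cdot,0)=u(\cdot,0)\). The scalar contraction \(\mathcal U=V'V^*\) therefore maps \(Vu(\cdot,0)\) to \(V'u(\cdot,0)\).

The kernel of \(\mathcal U\) from \((\theta,X)\) to \((\theta',X')\) vanishes unless \(|\theta-\theta'|\le2L'^{-1/2}\). Put \(d_\theta=|\ell_\theta|+L^{-1/2}|y_\theta|\). By \eqref{ker}, the kernel is \(O_D((1+d_\theta(X'-X))^{-D})\).

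If \(\omega_z^{L'}(\theta',X')=1\), then \eqref{taylor} gives \(d_\theta(X'-z)\lesssim L^{\delta-\delta^2}\). If \(\omega_z^L(\theta,X)=0\), then \(d_\theta(X-z)\ge L^\delta\). When both hold, the kernel is \(O_D(d_\theta(X-z)^{-D})\). Split a vector by \(\omega^L_z\) and apply the Cauchy--Schwarz inequality to the part outside. This gives
\[
 \mathcal U^*\omega_z^{L'}\mathcal U\le2\omega_z^L+\epsilon_z,
\]
where \(\epsilon_z\ge0\) is a bounded function with \(\|\epsilon_z\|_1\lesssim L^{-10}\).

Tensor with right multiplication by \(\Lambda|c_z|^2\) on \(L^2(\M)\), and sum in \(z\). We obtain \(\mathcal U^*\Lambda H_S^{L'}\mathcal U\le2\Lambda H_S^L+E\), with \(E\ge0\) and \(\|E\|_1\lesssim\Lambda L^{-10}m(S)\).

The function \(g\) is operator monotone and \(g(0)=0\). Hansen's inequality \cite{hansen} therefore gives \(\mathcal U^*g(H)\mathcal U\le g(\mathcal U^*H\mathcal U)\) for \(H\ge0\) and any contraction \(\mathcal U\). Hence
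\[
 \mathcal U^*g(\Lambda H_S^{L'})\mathcal U\le g(2\Lambda H_S^L+E).
\]
Take \(T=g(2\Lambda H_S^L+E)-g(2\Lambda H_S^L)\). The resolvent identity gives \(\|T\|_1\le\|E\|_1\).
\end{proof}

To merge intervals we use the following inequality for positive \(H_1,\dots,H_M\):
\begin{equation}\label{merge}
 \Big\|\sum g(H_i)-g\Big(\sum H_i\Big)\Big\|_1\le M^{1/2}\sum_{i\ne j}\|H_i^{1/2}H_j^{1/2}\|_1.
\end{equation}
Indeed, let \(Y\) be the column \((H_i^{1/2})\) and let \(D=\operatorname{diag}(H_i)\). The difference equals
\[
 Y^*(1+D)^{-1}\,(YY^*-D)\,(1+YY^*)^{-1}Y.
\]
The outer factors have norms at most \(M^{1/2}\) and \(1\), and the middle factor is the off-diagonal part of \(YY^*\).

Let \(L_*\) be a large constant and let \(N>L_*^2\) be a power of two. Starting from \(L_J=N\), let \(L_{j-1}\) be the least power of two that is at least \(L_j^{1-\delta}\). Stop at the first value \(L_0\le L_*^2\). Then \(L_0\ge L_*\). For \(t_0\in\R\), let \(\mathcal I_j\) be the partition of \(\R\) with endpoints \(t_0+L_j\Z\). Implicit constants below are independent of \(L_*\).

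\begin{proposition}\label{prop:en}
Suppose that \(c\) is \(L_*^\delta\)-sparse up to scale \(N\). Suppose that \(c_z=0\) whenever \(t_z\) is within \(L_j^{1-\delta}\) of \(t_0+L_j\Z\) for some \(j\). If \(\|f\|_2^2\le m^{1-2/p}\) and \(B\ge L_*\), then
\[
 |\langle c,F\rangle|\lesssim L_*^{-c_3}h_0m
\]
for some \(c_3=c_3(p)>0\).
\end{proposition}
\begin{proof}
We verify the hypotheses of Lemma~\ref{lem:loc} by bounding the energies
\[
 \cE_j=\sum_{I\in\mathcal I_j}\cQ_I^{L_j}\big(g(2^jH_I^{L_j})\big).
\]
Only intervals inside \([-2N,2N]\) contribute, and there \(u\) and \(F\) are comparable. Since \(g\le1\), we have \(\cE_J\lesssim\|f\|_2^2\).

Fix \(j\ge1\) and write \(L=L_j\). Each \(I\in\mathcal I_j\) contains at most \(L^\delta\) intervals \(I'\in\mathcal I_{j-1}\). Lemma~\ref{lem:tr} gives
\[
 \cE_{j-1}\le\cE_j+\sum_I\cQ_I^L(E_I),\qquad
 E_I=\sum_{I'\subset I}\big(g(2^jH^L_{I'})+T_{I'}\big)-g(2^jH_I^L).
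\]
Clearly \(\|E_I\|_\infty\lesssim L^\delta\). We estimate \(\|E_I\|_1\) on \(\R^2\times I\) by \eqref{merge}.

Put \(\lambda=L^{2\delta}\). The parts of \(c\) in distinct subintervals \(I',I''\) are \(\lambda\)-sparse and separated in time by \(L/\lambda\). For \(|v-\theta|\le L^{-1/2}\), the points counted in \(H^L_{I'}(\theta,X)\) lie in the box of direction \(v\) and widths \((\lambda,\lambda L^{1/2})\) centered at \(X\). After a translation in time, Proposition~\ref{prop:inc} gives
\begin{align*}
 \sum_\theta\int_{\R^2\times I}\|(H^L_{I'})^{1/2}(H^L_{I''})^{1/2}\|_1\,dX
 &\lesssim\lambda^2L^2\cF_1(\lambda,\lambda L^{1/2})\\
 &\lesssim L^{2-c_0+C\delta}m(I).
\end{align*}
Also \(2^j\lesssim_\delta L^\delta\), because \(j\lesssim\delta^{-1}\log\log L\). Hence \(\sum_I\|E_I\|_1\lesssim L^{2-c_0+C\delta}m\). By \eqref{hol} and \eqref{caps}, for small \(\delta\),
\[
 \cE_{j-1}-\cE_j\lesssim L^{-1+\delta}\big(L^{2-c_0+C\delta}m\big)^{1-2/p}B^2L^{4/p-1}\le L^{-c_0/3}h_0^2m.
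\]
We have \(\|f\|_2^2\le B^{-2}h_0^2m\le L_0^{-1}h_0^2m\). Summing in \(j\) therefore gives \(\cE_0\lesssim L_0^{-c_0/3}h_0^2m\).

Now put \(L=L_0^{1-2\delta}\) and \(H=H_\R^L\). Since \(L^{1+\delta}\le L_0^{1-\delta}\), each \(H_I^L\) with \(I\in\mathcal I_0\) is supported in \(\R^2\times I\). Apply Lemma~\ref{lem:tr} with \(I'=I\), use \(g(2x)\le2g(x)\), and bound the term \(T\) by \eqref{hol} and \eqref{caps}. This gives
\[
 \sum_\theta\int\tr\big(g(H)|F^L_\theta|^2\big)\lesssim L_0\big(\cE_0+L_0^{-1}h_0^2m\big)\lesssim L^{1-c_0/4}h_0^2m.
\]

Let \(\epsilon=L^{-c_0/8}\) and \(\pi_\theta=1_{[\epsilon,\infty)}(H(\theta,\cdot))\). Then \(\pi_\theta\le2g(H)/\epsilon\), so \eqref{ha} holds with \(c_1=c_0/8\). Moreover, \(\tr(H(1-\pi_\theta))\le\epsilon\rk H\). The Cauchy--Schwarz inequality therefore gives
\[
 \sum_z\omega_z^L\|c_z(1-\pi_\theta)\|_1\le\epsilon^{1/2}\sum_z\omega_z^L\rk c_z.
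\]
We have \(|k_\theta|\lesssim L^{-3/2}\), and the mass of \(k_\theta(z-\cdot)\) outside the support of \(\omega_z^L\) is \(O(L^{-10})\). The left side of \eqref{hb} is thus \(O(\epsilon^{1/2}L^{1/2+3\delta}m)\). For small \(\delta\), Lemma~\ref{lem:loc} applies with \(c_1=c_0/20\).
\end{proof}

\subsection{Removing the dense parts}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
We first show that \(B(N)\) is bounded. Let \(N>L_*^2\) be a power of two with \(B(N)\ge L_*\), and let \(c\) be any configuration of mass \(m\) in \(|t|\le N\). We claim that
\begin{equation}\label{goal}
 |\langle c,F\rangle|\lesssim(1+L_*^{-c_4}B)\,m^{1-1/p}
\end{equation}
for some \(c_4=c_4(p)>0\).

Split \(f\) spectrally at height \(N^{-1/2}m^{-1/p}\). By \eqref{infty}, the lower part contributes \(O(m^{1-1/p})\). The upper part still satisfies \eqref{stand}, and its squared \(L^2\) norm is at most \(m^{1-2/p}\). We replace \(f\) by this part.

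Put \(r_0=L_*^{\delta/2}\), and run upward through the dyadic \(r\in[r_0,N]\). For each dyadic cube \(Q\) of side \(r\), let \(p_Q=1_{(r^{5/4},\infty)}(\mu(Q))\), computed from the current configuration. For \(z\in Q\), remove \(c_z^{(r)}=c_zp_Q\) and keep \(c_z(1-p_Q)\). Then \(\sum_Q\tr p_Q\le r^{-5/4}m\).

We apply Lemma~\ref{lem:loc} to \(c^{(r)}\) with \(L=r\). On each dyadic cube of side \(r\), let \(\pi\) be the supremum of the \(p_Q\) with \(Q\) within distance \(r^{25/24}\) of that cube. Take \(\pi_\theta=\pi\) for all \(\theta\). Rapid decay of \(k_\theta\) gives \eqref{hb}. Also \(\int\tr\pi\lesssim r^{15/8}m\). Since \(\pi\) is constant on cubes of side \(r\), \eqref{hol} and Lemma~\ref{lem:env} give
\begin{align*}
 \sum_\theta\|F^r_\theta\pi\|_2^2&\lesssim\int\tr\Big(\pi\,W_r*\sum_\theta|F^r_\theta|^2\Big)\\
 &\lesssim(r^{15/8}m)^{1-2/p}B^2r^{4/p-1}\le r^{15/16}h_0^2m.
\end{align*}
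Thus the removed parts contribute \(O(\sum_rr^{-c_2}h_0m)=O(r_0^{-c_2}h_0m)\).

Each later projection is constant on the earlier cubes, so it preserves their bounds. The remaining configuration therefore satisfies \(\|\mu(Q)\|_\infty\le r^{5/4}\) on dyadic cubes of side \(r\in[r_0,N]\). Smaller cubes contain \(O(r^3)\) lattice points. Hence this configuration is \(L_*^\delta\)-sparse up to scale \(N\).

Averaging over \(t_0\in[0,N]\), we find a grid for which the points excluded in Proposition~\ref{prop:en} have mass \(O(\sum_jL_j^{-\delta}m)=O(L_*^{-\delta}m)\). By \eqref{pair} and \eqref{caps}, they contribute \(O(L_*^{-\delta/2}h_0m)\). Proposition~\ref{prop:en} bounds the rest and proves \eqref{goal}.

Given \(\Lambda>0\), let \(c_z\) be the partial isometry in the polar decomposition of \(F(z)1_{(\Lambda,\infty)}(|F(z)|)\), for finitely many points of a lattice translate. If \(m\) is the total rank, then \(\langle c,F\rangle\ge\Lambda m\). Thus \eqref{goal} bounds \(\Lambda^pm\) by \(C(1+L_*^{-c_4}B)^p\). Integrating over the translates gives \(A(N)\lesssim1+L_*^{-c_4}B(N)\).

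If \(N\le L_*^2\) or \(B(N)<L_*\), then \(A(N)\lesssim L_*\). A general \(N\) can be rounded up to a power of two at the cost of a fixed factor. Choosing \(L_*\) large, we conclude that
\[
 A(N)\le C+\tfrac12B(N)\qquad(N\ge1).
\]
Since \(\min\{1,N/N'\}B(N')\le B(N)\), this implies \(B(N)\le1+C+\frac12B(N)\). As \(B(N)\) is finite, it is bounded independently of \(N\).

This holds for every \(4<p<\infty\). Real interpolation between two such exponents gives
\begin{equation}\label{strong}
 \|\mathcal Tf\|_{L^p(|t|\le N)}\lesssim_pN^{1/2-1/p}\|f\|_p.
\end{equation}
To return to \(U(t)\), split \(\psi(|\xi|)\) smoothly into finitely many pieces, each supported after a rotation in \(|\xi_2|\le\xi_1\). There \(\beta\beta_0=1\) and \(|\xi|=\xi_1(1+\Phi(v))\), where \(\Phi(v)=\sqrt{1+v^2}-1\) on \([-1,1]\). Extend \(\Phi\) to an element of \(\mathfrak C\). On each piece, \(U(t)f(s,x)=\mathcal Tf(s+t,x,t)\). Apply \eqref{strong} on \(|t|\le2N\) and dilate by \(N\). The dilation contributes \(N^{-1/p}\), which gives \(N^{\sigma(p)}\).
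\end{proof}

\section{Sobolev estimates and quantum waves}\label{s6}

\subsection{Summation over annuli}
The envelope bounds show that \(|U(t)P_{2^j}F|^2\) becomes small when averaged at scales larger than \(2^{-j}\). We use this to sum in \(\ell^p\). For a scalar principle of this kind, see Pramanik, Rogers and Seeger \cite{prs}.

\begin{proof}[Proof of Theorem~\ref{thm:sob}]
Put \(r=p/2\), \(v_j=\phi(t)U(t)P_{2^j}F\) and \(a_j=2^{j\sigma(p)}\|P_{2^j}F\|_p\). It suffices to consider finitely many \(j\).

We use two facts from \cite[Section 5.2]{ll}. The kernel of \(U(t)\psi_0(D)\) is bounded in \(L^1\) for \(t\in I\), and this remains true for any smooth compactly supported cutoff. This controls the low frequencies. For functions with spatial spectra in the dyadic annuli, the Littlewood--Paley inequality on \(I\times\R^2\) gives
\[
 \Big\|\sum v_j\Big\|_p^2\lesssim\Big\|\sum|v_j|^2\Big\|_r+\Big\|\sum|v_j^*|^2\Big\|_r.
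\]
We bound the first term; the second is treated in the same way.

Since \(B\lesssim1\), Lemmas~\ref{lem:env} and~\ref{lem:orth} with \(\sigma=1\), together with \eqref{cs}, give in the model
\[
 \big\|W_L*|\phi(t/N)\mathcal Tf|^2\big\|_{p/2,\infty}\lesssim(N/L)^{1-4/p}N^{2/p}\|f\|_p^2\qquad(1\le L\le N).
\]
The left side is the squared norm of a column depending linearly on \(f\). Real interpolation in \(p\) therefore upgrades the weak norm to the strong norm. Dilating as above, we obtain
\[
 \big\|W_{2^{-k}}*|v_j|^2\big\|_r\lesssim2^{-\epsilon(j-k)}a_j^2\qquad(0\le k\le j),\quad\epsilon=1-4/p.
\]

Let \(\mathbb E_k\) be the conditional expectation onto dyadic cubes of side \(2^{-k}\) in \(I\times\R^2\). Put \(y_j=\mathbb E_j(W_{2^{-j}}*|v_j|^2)\). By \eqref{cs}, \(|v_j|^2\lesssim y_j\). Also \(\mathbb E_ky_j\lesssim W_{2^{-k}}*|v_j|^2\), so
\begin{equation}\label{gain}
 \|\mathbb E_ky_j\|_r\lesssim2^{-\epsilon(j-k)}a_j^2.
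\end{equation}

For a positive sequence \((x_i)_{i\ge1}\) adapted to a filtration with expectations \(E_i\), we have
\begin{equation}\label{ros}
 \Big\|\sum x_i\Big\|_r\le K_r\Big(\sum\|x_i\|_r^r\Big)^{1/r}+K_r\Big\|\sum_{i\ge2}E_{i-1}x_i\Big\|_r.
\end{equation}
To see this, separate the first term and take independent signs \(\varepsilon_i\). The average of \((\sum\varepsilon_ix_i^{1/2})^2\) is \(\sum x_i\). The noncommutative Burkholder inequality \cite[Theorem 5.1]{jx} bounds the \(L^{2r}\) norm of a martingale by the \(\ell^{2r}\) sum of the norms of its differences and by its two conditional square functions. Applied to the differences \(\varepsilon_ix_i^{1/2}\), it gives \eqref{ros}.

Choose an integer \(n_0\) with \(K_r2^{-\epsilon n_0}\le1/2\), and restrict \(j\) to one residue class modulo \(n_0\). Put \(T_n=\|\sum_{j\ge nn_0}\mathbb E_{j-nn_0}y_j\|_r\). By \eqref{gain} and \eqref{ros},
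\[
 T_n\le C2^{-\epsilon nn_0}\|(a_j)\|_{\ell^p}^2+K_rT_{n+1}.
\]
Since \(T_n=0\) for large \(n\), iteration gives \(T_0\lesssim\|(a_j)\|_{\ell^p}^2\). This proves the first assertion.

The multipliers \(2^{j\sigma(p)}P_{2^j}J^{-\sigma(p)}\) have uniformly integrable kernels and boundedly overlapping supports. Interpolation between \(L^2\) and \(L^\infty\) gives \(\|(a_j)\|_{\ell^p}\lesssim\|J^{\sigma(p)}F\|_p\). Hence \eqref{ls} holds at \(s=\sigma(p)\).
\end{proof}

\subsection{Transference}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
We use \cite[Proposition 5.3]{ll}, applied to the translation action on \(\mathcal D\). Suppose that scalar kernels \(K_t\), \(t\in I\), have a common integrable majorant, and that convolution with them maps \(L^p(\R^2;L^p(\mathcal D))\) to \(L^p(I\times\R^2;L^p(\mathcal D))\) with norm \(C\). The proposition states that the quantum multipliers with symbols \(\widehat K_t\) then map \(L^p(\mathcal D)\) to \(L^p(I;L^p(\mathcal D))\) with norm at most \(C\).

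Take \(\widehat K_t(\xi)=e^{it|\xi|}\langle\xi\rangle^{-\sigma(p)}\psi_0(2^{-n}\xi)\). For each \(n\), the integrable majorant is constructed in \cite[Section 5.5]{ll}. Theorem~\ref{thm:sob} bounds the Euclidean norms uniformly in \(n\). Applying the quantum multipliers to \(J_\Theta^{\sigma(p)}x\) gives
\[
 \|U_\Theta(t)\psi_0(2^{-n}D_\Theta)x\|_{L^p(I;L^p(\mathcal D))}\le C_p\|J_\Theta^{\sigma(p)}x\|_{L^p(\mathcal D)}.
\]
As \(n\to\infty\), the functions on the left converge to \(U_\Theta(t)x\) in \(L^2\), and hence in measure. Fatou's lemma \cite{fk} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bd} J. Bourgain and C. Demeter, \emph{The proof of the \(\ell^2\) decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{cdw} A. Cushman, C. Demeter and S. Wu, \emph{Diameter-free reverse inequalities and superorthogonality}, arXiv:2609.13105.
\bibitem{fk} T. Fack and H. Kosaki, \emph{Generalized \(s\)-numbers of \(\tau\)-measurable operators}, Pacific J. Math. 123 (1986), 269--300.
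\bibitem{ggm} S. Gan, L. Guth and D. Maldague, \emph{An exceptional set estimate for restricted projections to lines in \(\R^3\)}, J. Geom. Anal. 34 (2024).
\bibitem{gsw} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019), 1844--1863.
\bibitem{gwz} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in \(\R^3\)}, Ann. of Math. 192 (2020), 551--581.
\bibitem{hansen} F. Hansen, \emph{An operator inequality}, Math. Ann. 246 (1980), 249--250.
\bibitem{hs} D. He and A. Sikora, \emph{Resolvent growth, Bochner--Riesz summability, and the Fefferman obstruction}, arXiv:2612.14230.
\bibitem{hns} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. 206 (2011), 55--92.
\bibitem{hlw} G. Hong, X. Lai and L. Wang, \emph{Noncommutative Bourgain's circular maximal theorem and a local smoothing estimate on the generalized Moyal planes}, arXiv:2501.08832.
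\bibitem{jx} M. Junge and Q. Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities}, Ann. Probab. 31 (2003), 948--995.
\bibitem{ll} X. Lai and S. Liu, \emph{Two-dimensional local smoothing in noncommutative spaces and its applications}, arXiv:2611.30520.
\bibitem{openai} OpenAI, manuscript on Euclidean local smoothing, October 25, 2026. See also X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
\bibitem{px} G. Pisier and Q. Xu, \emph{Non-commutative \(L^p\)-spaces}, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459--1517.
\bibitem{prs} M. Pramanik, K. Rogers and A. Seeger, \emph{A Calder\'on--Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators}, Studia Math. 202 (2011), 1--15.
\bibitem{sogge} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991), 349--376.
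\bibitem{wolff} T. Wolff, \emph{Local smoothing type estimates on \(L^p\) for large \(p\)}, Geom. Funct. Anal. 10 (2000), 1237--1288.
\end{thebibliography}
\end{document}
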